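\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\area{\operatorname{area}}
\def\oM{\overline{M}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\title{Minimal surfaces with two ends in arbitrary codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\em Abstract: We show that a complete orientable minimal surface with finite total
curvature and two embedded ends has genus zero, in a euclidean space of any dimension.
More generally, we classify the orientable minimal surfaces with the area growth of two
planes that have finite genus or infinitely many symmetries.}

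\bigskip

\section{Introduction}
Our goal is the following result.
\begin{theorem}
\label{thm-ends}
Let $\Sigma$ be a complete, connected, orientable minimal surface immersed in $\R^n$, with
finite total curvature and exactly two ends, both embedded. Then $\Sigma$ has genus zero.
\end{theorem}
By an embedded end we mean an end of multiplicity one. Such an end is a graph, of at most
logarithmic growth, over the exterior of a disk in its limit tangent plane.
(When $n\geq 4$, an end of higher multiplicity can also be free of self-intersections.
Such ends are not meant here.)

\medskip

For $n=3$, Theorem \ref{thm-ends} is Schoen's characterization of the catenoid
\cite{schoen}. His proof is by Alexandrov reflection, which is confined to hypersurfaces.
In higher codimension, Hoffman and Osserman \cite[Proposition 6.6]{HO} found all the
examples of genus zero. The existence of examples of positive genus has been an open
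question, even for planar ends in $\R^4$; it is posed in that form by Lee \cite{lee}, who
credits it to Choe. For planar ends, genus one was excluded by Lamm and Sch\"atzle
\cite{LS} and by Lee. Lee also excluded hyperelliptic surfaces of genus different from
four whose ends are planar and positioned like those of a complex curve.

\medskip

Theorem \ref{thm-ends} is part of a statement about area growth. The density at infinity
of a properly immersed minimal surface is
$$\Theta(\Sigma)=\lim_{R\to\infty}\frac{\area(\Sigma\cap B(0,R))}{\pi R^2}.$$
Only planes have $\Theta=1$. A connected surface with $\Theta=2$ is embedded, by the
monotonicity formula. In $\R^3$ these surfaces are now completely known.
\begin{theorem}[Bi \cite{bi}]
\label{thm-R3}
A connected, properly embedded minimal surface in $\R^3$ with $\Theta=2$ is a catenoid or a
singly periodic Scherk surface.
\end{theorem}
Meeks and Wolf \cite{MW} had proved this for surfaces with an infinite symmetry group.
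Both papers depend on Alexandrov reflection, and we use neither. In $\R^n$, Edelen, Franco
Reyna and Minter \cite{EFM} have classified the area-minimizing surfaces with $\Theta=2$.

\medskip

Our main theorem extends the theorems of Schoen and of Meeks and Wolf to every codimension.
A symmetry of $\Sigma$ is a bijection of $\Sigma$ induced by an isometry of $\R^n$.
\begin{theorem}
\label{thm-main}
Let $\Sigma$ be a connected, orientable, properly immersed minimal surface in $\R^n$ with
$\Theta(\Sigma)=2$. Assume that $\Sigma$ has finite genus or infinitely many symmetries.
Then $\Sigma$ is a complex parabola, a Hoffman--Osserman annulus or a Scherk tower.
\end{theorem}
These surfaces are described below. A complete minimal surface of finite total curvature is
proper, it has finite genus, and $\Theta$ is the sum of the multiplicities of its ends.
So Theorem \ref{thm-main} contains Theorem \ref{thm-ends}.

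\begin{remark}
Orientability cannot be dropped. In Appendix \ref{app-nonorientable} we write down a minimal
projective plane in $\R^4$ with two embedded planar ends. We do not know whether the
assumption on the genus or the symmetries can be dropped from Theorem \ref{thm-main} when
$n\geq 4$.
\end{remark}

\subsection{Examples}
\label{sec-examples}
We write $\langle a,b\rangle=\sum a_ib_i$ for the complex bilinear product on $\C^n$, and
call $a$ null if $\langle a,a\rangle=0$. The following surfaces are understood up to
similarities and inclusions $\R^m\subset\R^n$.
\begin{itemize}
\item The {\em complex parabola} is $\{(z,z^2)\,:\,z\in\C\}\subset\C^2=\R^4$. It has one
end, of multiplicity two.
\item The {\em Hoffman--Osserman annuli} are parametrized on $\C^*$ by
\begin{equation}
\label{eq-HO}
X(z)=\Re\left(\frac{a}{z}+bz\right)+c\log|z|.
\end{equation}
Here $a,b\in\C^n$ are linearly independent null vectors, $c\in\R^n$ is orthogonal to both,
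and $|c|^2=2\langle a,b\rangle$. These surfaces span at most five dimensions. They include
the catenoid and, for $c=0$, the complex hyperbolas in $\C^2$, among which is the
Lagrangian catenoid $zw=1$.
\item Let $(x_1,x_2,x_3)$ be a singly periodic Scherk surface in $\R^3$ with vertical period.
The harmonic conjugate $x_3^*$ of $x_3$ is single valued. The {\em Scherk towers} are the
surfaces
\begin{equation}
\label{eq-tower}
(x_1\cos\tau,\;x_2\cos\tau,\;x_3^*\sin\tau,\;x_3)\in\R^4,\qquad 0\leq\tau<\pi/2.
\end{equation}
They have infinite genus.
\end{itemize}

\subsection{Consequences}
The three corollaries below are proved in Appendix \ref{app-corollaries}. The first one
determines the orientable minimal smoothings of a transverse double point in $\R^4$.
\begin{corollary}
\label{cor-planes}
Let $\Pi_1,\Pi_2\subset\R^4$ be planes with $\Pi_1\cap\Pi_2=\{0\}$. Let $\Sigma$ be a
connected, orientable, properly immersed minimal surface in $\R^4$ such that
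$\frac1R\Sigma$ converges as a varifold to $\Pi_1\cup\Pi_2$, with multiplicity one, as
$R\to\infty$. Then for some orthogonal complex structure on $\R^4$, both planes are complex
lines and $\Sigma$ is a complex hyperbola.
\end{corollary}
\begin{corollary}
\label{cor-curvature}
A complete, connected, orientable minimal surface of genus $g\geq 1$ in $\R^n$ satisfies
$\int|K|\geq 4\pi(g+1)$.
\end{corollary}
This bound is classical in $\R^3$, where it is attained for every $g$ \cite{WW}.
\begin{corollary}
\label{cor-willmore}
A smooth immersion in $\R^n$ of a closed, connected, orientable surface of positive genus
with $\int|H|^2\leq 8\pi$ is an embedding.
\end{corollary}
Here $|H|=1$ on the unit sphere. Below $8\pi$ this is due to Li and Yau \cite{LY}. At $8\pi$
it is proved for tori in \cite{LS}, and it fails for spheres.

\section{Preliminaries}
\subsection{Algebraic minimal maps}
We handle the non-periodic and the periodic surfaces together. Let $\xi=(0,\cdots,0,1)$ and
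write $y=y'+y_n\xi$ with $y'\perp\xi$. From now on $\Lambda$ is one of the two groups
$$\Lambda=0,\qquad\Lambda=2\pi\Z\,\xi.$$
If $a$ is a null vector, then $\Re a$ and $\Im a$ are orthogonal and have equal length, so
\begin{equation}
\label{eq-null}
|\Re(\zeta a)|=\frac{1}{\sqrt2}|\zeta|\,|a|\qquad\text{for }\zeta\in\C.
\end{equation}
In particular a null vector which is real, or purely imaginary, is zero.
\begin{definition}
Let $\Gamma$ be a compact connected Riemann surface. An algebraic minimal map on $\Gamma$ is
a harmonic map $Y$, from the complement of a finite subset of $\Gamma$ to $\R^n/\Lambda$,
such that the $\C^n$-valued form $\partial Y$ is meromorphic on $\Gamma$ and
$\langle\partial Y,\partial Y\rangle=0$. If $\Lambda\neq 0$ we also require all poles of
$\partial Y$ to be simple. We call $Y$ flat if $2\partial Y=v\eta$ for a constant null vector
$v$ and a meromorphic $1$-form $\eta$.
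\end{definition}
Branch points and constant maps are allowed. Let $t$ be a coordinate centered at a pole of
$\partial Y$. The leading coefficient of $\partial Y$ is null, and the period of $Y$ around
the pole belongs to $\Lambda$. This has the following consequences.

If $\Lambda=0$, the residue is real, so the pole is not simple. Call its order $\theta+1$,
where $\theta\geq1$ is an integer. Then
\begin{equation}
\label{eq-end0}
Y=\Re(a\,t^{-\theta})+O\big(|t|^{1-\theta}\,|\log|t||\big)\qquad\text{with $a\neq 0$ null.}
\end{equation}

If $\Lambda\neq0$, the imaginary part of the residue of $2\partial Y$ lies in $\Z\xi$. So the
residue is $-2\theta(v+i\epsilon\xi)$, where $2\theta$ is a positive integer,
$\epsilon=\pm1$, and $v$ is a real unit vector orthogonal to $\xi$. Then
\begin{equation}
\label{eq-end1}
Y=-2\theta\,v\log|t|+2\theta\epsilon\,\xi\arg t+\text{smooth}.
\end{equation}

In both situations we call $\theta$ the {\em weight} of the pole. It is the contribution of
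this end to the density at infinity of the surface lifted to $\R^n$.

\subsection{Setup}
\label{sec-setup}
Let $\oM$ be a compact connected Riemann surface of genus $g$ and
$M=\oM\setminus\{e_1,\cdots,e_r\}$. Let $X:M\to\R^n/\Lambda$ be an algebraic minimal map such
that $\Phi=2\partial X$ has a pole at each $e_j$, of weight $\theta_j$. We assume:
\begin{itemize}
\item[(H1)] $X$ is a proper embedding and is not flat.
\item[(H2)] No nonzero translation of $\R^n/\Lambda$ preserves $X(M)$ and its orientation.
\item[(H3)] $\theta_1+\cdots+\theta_r=2$.
\end{itemize}
Most of the paper is devoted to
\begin{theorem}
\label{thm-genus}
Under these assumptions, $g=0$.
\end{theorem}
Theorem \ref{thm-main} results from Theorem \ref{thm-genus} and the next two propositions,
which are proved in Appendices \ref{app-reduction} and \ref{app-genus0}.
\begin{proposition}
\label{prop-reduction}
Let $\Sigma$ be as in Theorem \ref{thm-main}. Up to a similarity, $\Sigma$ is the preimage in
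$\R^n$ of $X(M)$, for some $\Lambda$ and $X$ as above.
\end{proposition}
\begin{proposition}
\label{prop-genus0}
If $g=0$, the preimage of $X(M)$ in $\R^n$ is one of the surfaces of Section
\ref{sec-examples}.
\end{proposition}

\subsection{The mechanics behind Theorem \ref{thm-genus}}
This subsection is motivation only. A useful comparison is the argument by which Hoffman,
Traizet and White \cite{HTW} prevent handles from escaping in their construction of
genus-$g$ helicoids; it has its origin in the work of Traizet \cite{traizet}. They consider
two sheets joined by small catenoidal necks, and evaluate one flux in two ways. It must
vanish, yet a residue computation expresses it through the interactions between pairs of
necks, and these all have the same sign. So there is at most one neck.

In $\R^3$ the model is as follows. If the necks have sizes $c_i>0$ and positions $p_i\in\C$,
the upper sheet is close to the graph of $u=\sum c_i\log|z-p_i|$, and the force on the $i$-th
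neck is proportional to
$$F_i=\sum_{j\neq i}c_ic_j\,\frac{p_j-p_i}{|p_j-p_i|^2}.$$
When there are several necks, $F_i$ cannot vanish at a vertex of their convex hull.

\medskip

We cannot use this as it stands. Our surface is not close to any limit, so it has no necks
to speak of. Moreover, in higher codimension the $c_i$ become vectors, and their products
need not be positive. Still, the set of pairs of necks has an exact counterpart.

To see this, use the slope $\omega=2u_z$ as a parameter. Near the $i$-th neck,
$$z=p_i+c_i\,\omega^{-1}-\overline{F_i}\,\omega^{-2}+\cdots$$
Now subtract two points which have the same slope and lie near $p_i$ and $p_j$. The
difference describes a new surface, with a neck at the relative position $p_i-p_j$, subject
to the relative force $F_i-F_j$. This surface makes sense without any approximation. It is
parametrized by $Y=X(p)-X(q)$, where $p\neq q$ run over the pairs of points with the same
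normal, and it is minimal.

On this surface we take the flux of the field $y/|y|^2$ which governs the attraction, and
again evaluate it in two ways. The divergence theorem gives an integral over pairs in which
every pair contributes with the same sign. Residues give the number of ends of $Y$ minus its
number of zeros. For a surface of genus $g$ with two catenoidal ends in $\R^3$, the Gauss map
has degree $g+1$. Then $Y$ has $4g$ ends, and it vanishes at the $4g$ branch points of the
Gauss map. So the flux is zero, every pair contributes zero, and this forces $g=0$.

\medskip

In $\R^n$ there are in general too few pairs with the same tangent plane. The right
condition turns out to be the single equation $\langle\Phi(p),\Phi(q)\rangle=0$.

\begin{remark}
Adding minimal surfaces of $\R^3$ at points with the same normal is a classical operation,
studied by Rosenberg and Toubiana \cite{RT}. A sum over pairs of points with the same normal,
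of a different form, is used by Bi \cite{bi} once two planes of symmetry have been found.
\end{remark}

\subsection{The function $\varrho$ and the flux inequality}
Define $\varrho\geq0$ on $\R^n/\Lambda$ by
$$\varrho(y)=|y|\quad\text{if }\Lambda=0,\qquad
\varrho(y)^2=2\cosh|y'|-2\cos y_n\quad\text{if }\Lambda\neq0.$$
The gradient of $\log\varrho$ is the field $y/|y|^2$, summed over the translates by $\Lambda$.
\begin{proposition}
\label{prop-flux}
Let $Y\not\equiv0$ be an algebraic minimal map on $\Gamma$.
\begin{enumerate}
\item For each $\gamma\in\Gamma$ there is a number $\nu_\gamma(Y)$, zero for all but finitely
many $\gamma$, such that
$$\log\varrho(Y)=\nu_\gamma(Y)\log|t|+O(1)$$
in a coordinate $t$ centered at $\gamma$. If $Y(\gamma)=0$, then $\nu_\gamma(Y)\geq1$.
\item $\sum_{\gamma\in\Gamma}\nu_\gamma(Y)\leq0$.
\item If the sum is zero and $Y$ is not constant, then $Y$ is flat: $2\partial Y=v\eta$.
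Moreover, the plane $\Pi$ spanned by $\Re v$ and $\Im v$ contains $\Lambda$, and $Y$ takes its
values in $\Pi/\Lambda$.
\end{enumerate}
\end{proposition}
The proof is in Appendix \ref{app-flux}. For $\Lambda=0$ this is the monotonicity formula,
obtained as in \cite{EWW} from the subharmonicity of $\log|Y|$ \cite{BR}.

\subsection{The curve $Z$ and the maps $Y_\Gamma$}
\label{sec-Z}
Let $L$ be the canonical bundle of $\oM$ twisted by the polar divisor of $\Phi$, so that the
components of $\Phi$ are holomorphic sections of $L$. By (H3), the polar divisor has degree
$2+r\leq4$ if $\Lambda=0$, and degree $r\leq4$ if $\Lambda\neq0$. Hence
\begin{equation}
\label{eq-d}
d:=\deg L\leq 2g+2.
\end{equation}
Let $\pi_1,\pi_2$ be the projections of $\oM\times\oM$ and let $D$ be the diagonal. The formula
$$B(p,q)=\langle\Phi(p),\Phi(q)\rangle$$
defines a holomorphic section of $\pi_1^*L\otimes\pi_2^*L$, symmetric in $p$ and $q$.

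\medskip

Suppose that $B\not\equiv0$, and let $\mu$ be its order of vanishing along $D$. Writing
$\Phi=\phi(z)dz$ in a chart of $M$, we have
$$\langle\phi(z),\phi(w)\rangle=-\tfrac12\langle\phi(z)-\phi(w),\phi(z)-\phi(w)\rangle$$
because $\phi$ is null. So $\mu\geq2$. Let $s_j\geq0$ be the order of vanishing of $B$ along
$\{e_j\}\times\oM$, which is also its order along $\oM\times\{e_j\}$, and let $s=\sum s_j$. Set
$$Z=\operatorname{div}B-\mu D-\sum_{j=1}^r s_j\left(\{e_j\}\times\oM+\oM\times\{e_j\}\right).$$
This is an effective divisor, possibly zero. Its components include neither the diagonal
nor any fiber over an end. Let $\delta\geq0$ be its intersection number with a fiber of either
projection. Since $D\cdot D=2-2g$,
\begin{equation}
\label{eq-intersection}
\delta=d-\mu-s,\qquad Z\cdot D=2d-\mu(2-2g)-2s=2\delta+2\mu g.
\end{equation}

Write $Z=\sum m_\Gamma\Gamma$ with $\Gamma$ irreducible and $m_\Gamma\geq1$. We use the same
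letter $\Gamma$ for the normalization of a component, and $\pi_1,\pi_2:\Gamma\to\oM$ for the
induced maps. Only finitely many points of $\Gamma$ are sent to an end by $\pi_1$ or $\pi_2$.
Away from these points, define
$$Y_\Gamma=X\circ\pi_1-X\circ\pi_2.$$
\begin{lemma}
\label{lemma-Y}
$Y_\Gamma$ is an algebraic minimal map on $\Gamma$, and $Y_\Gamma\not\equiv0$.
\end{lemma}
\begin{proof}
The map is harmonic and $2\partial Y_\Gamma=\pi_1^*\Phi-\pi_2^*\Phi$ is meromorphic. If the
poles of $\Phi$ are simple, so are those of its pullbacks. Since $B$ vanishes on $\Gamma$,
$$\langle2\partial Y_\Gamma,2\partial Y_\Gamma\rangle=-2\langle\pi_1^*\Phi,\pi_2^*\Phi\rangle=0.$$
Finally $Y_\Gamma\not\equiv0$ because $X$ is injective and $\Gamma$ is not the diagonal.
\end{proof}

We prove Theorem \ref{thm-genus} by contradiction, so we suppose in Sections \ref{sec-case1},
\ref{sec-case2} and \ref{sec-case3} that $g\geq1$. If $B\not\equiv0$, then
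$\delta\leq2g\leq\mu g$ by \eqref{eq-d} and \eqref{eq-intersection}. This leaves three
possibilities:
\begin{equation}
\label{eq-cases}
\begin{array}{ll}
\bullet & \text{Case 1: $B\not\equiv0$ and $\delta<\mu g$,}\\
\bullet & \text{Case 2: $B\not\equiv0$ and $\delta=\mu g$,}\\
\bullet & \text{Case 3: $B\equiv0$.}
\end{array}
\end{equation}

\subsection{Organization of the paper}
Each case in \eqref{eq-cases} is ruled out in its own section. In Case 1 the flux has the
wrong sign. In Case 2 it vanishes, and we use the rigidity statement of Proposition
\ref{prop-flux}. In Case 3 the surface is a complex curve. The Appendix contains the flux
inequality, the passage from Theorem \ref{thm-genus} to the results of the Introduction, and
the non-orientable example.

\section{Case 1: $\delta<\mu g$}
\label{sec-case1}
Let $E=\sum\theta_je_j$. This is a divisor of degree $2$ on $\oM$, with coefficients in
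$\frac12\Z$. Let $\gamma$ be a point of a component $\Gamma$ of $Z$. We denote by $i_\gamma$ the
coefficient of $\gamma$ in the pullback of $D$ to $\Gamma$, and by $h_\gamma$ its coefficient in
$\pi_1^*E+\pi_2^*E$.
\begin{proposition}
\label{prop-order}
Assume that $B\not\equiv0$. For every component $\Gamma$ of $Z$ and every $\gamma\in\Gamma$,
$$\nu_\gamma(Y_\Gamma)\geq i_\gamma-h_\gamma.$$
\end{proposition}
In words, meeting the diagonal makes $Y_\Gamma$ vanish, meeting a fiber over an end makes it
grow, and the two effects may be added even when they occur at the same point. We postpone
the proof to Section \ref{sec-proof-order} and first draw the conclusion.
\begin{proposition}
Case 1 does not occur.
\end{proposition}
\begin{proof}
The sum of the numbers $m_\Gamma i_\gamma$ over all $\Gamma$ and $\gamma$ is $Z\cdot D$. The sum
of the numbers $m_\Gamma h_\gamma$ is $2\delta\deg E=4\delta$. Proposition \ref{prop-order} and
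\eqref{eq-intersection} give
\begin{equation}
\label{eq-balance}
\sum_\Gamma m_\Gamma\sum_{\gamma\in\Gamma}\nu_\gamma(Y_\Gamma)\;\geq\;Z\cdot D-4\delta
\;=\;2(\mu g-\delta).
\end{equation}
By Lemma \ref{lemma-Y} and Proposition \ref{prop-flux}, each inner sum on the left is at most
zero. In Case 1 the right side is positive, a contradiction.
\end{proof}
\begin{remark}
Inequality \eqref{eq-balance} holds whenever $B\not\equiv0$. We will need it again in Case 2.
\end{remark}

\subsection{A two-point estimate}
For $p\in\oM$, let $\theta(p)$ be the coefficient of $p$ in $E$.
\begin{lemma}
\label{lemma-twopoint}
Let $z,w$ be coordinates centered at points $p,q\in\oM$, taken from the same chart if $p=q$.
There is a constant $C$ such that for small nonzero $z$ and $w$,
\begin{align}
\label{eq-off}
\varrho(X(z)-X(w))&\leq C\,|z|^{-\theta(p)}|w|^{-\theta(q)}&&\text{if }p\neq q,\\
\label{eq-on}
\varrho(X(z)-X(w))&\leq C\,|z-w|\,|zw|^{-\theta(p)}&&\text{if }p=q.
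\end{align}
\end{lemma}
\begin{proof}
When $\Lambda\neq0$ we have $\varrho(y)\leq2e^{|y'|/2}$ for all $y$, and $\varrho(y)\leq C|y|$
on bounded subsets of $\R^n$.

If $\Lambda=0$, then $|X(z)|\leq C|z|^{-\theta(p)}$ by \eqref{eq-end0}. If $\Lambda\neq0$, then
$|X(z)'|\leq-2\theta(p)\log|z|+C$ by \eqref{eq-end1}. The same holds at $q$, and
\eqref{eq-off} follows from the triangle inequality.

Now let $p=q$ and $\theta=\theta(p)$. If $p\in M$, then \eqref{eq-on} holds because $X$ is
smooth. So let $p$ be an end. Recall that $\theta\geq1$ if $\Lambda=0$ and $\theta\geq\frac12$ if
$\Lambda\neq0$. By symmetry we may assume that $|w|\leq|z|\leq1$.

Suppose first that $|z-w|\leq|z|/2$. The pole of $\Phi$ has order $k=\theta+1$ if $\Lambda=0$
and $k=1$ if $\Lambda\neq0$. Either way $k\leq2\theta$. Integrating $\Phi$ along the segment
from $w$ to $z$, we find a lift of $X(z)-X(w)$ to $\R^n$ of norm at most $C|z-w||z|^{-k}$.
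This quantity is bounded when $\Lambda\neq0$. So in both situations
$$\varrho(X(z)-X(w))\leq C|z-w|\,|z|^{-2\theta}\leq C|z-w|\,|zw|^{-\theta}.$$

Suppose next that $|z-w|\geq|z|/2$. If $\Lambda=0$, then
$$\varrho(X(z)-X(w))\leq C|w|^{-\theta}=C|z|^{\theta}|zw|^{-\theta}\leq C|z|\,|zw|^{-\theta}.$$
If $\Lambda\neq0$, then $|X(z)'-X(w)'|\leq2\theta\log|z/w|+C$ by \eqref{eq-end1}, so
$$\varrho(X(z)-X(w))\leq C|z/w|^{\theta}=C|z|^{2\theta}|zw|^{-\theta}\leq C|z|\,|zw|^{-\theta}.$$
As $|z|\leq2|z-w|$, we obtain \eqref{eq-on}.
\end{proof}

\subsection{Proof of Proposition \ref{prop-order}}
\label{sec-proof-order}
Apply Lemma \ref{lemma-twopoint} at $p=\pi_1(\gamma)$ and $q=\pi_2(\gamma)$. Along $\Gamma$, the
coordinates $z$ and $w$ are holomorphic functions of a coordinate $t$ centered at $\gamma$.
(One of them may vanish identically. The corresponding point then lies in $M$, its factor in
the lemma is $1$, and the estimate holds by continuity.) By definition of $h_\gamma$, the
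product $|z|^{\theta(p)}|w|^{\theta(q)}$ is comparable to $|t|^{h_\gamma}$. If $p\neq q$, then
$i_\gamma=0$. If $p=q$, then $|z-w|$ is comparable to $|t|^{i_\gamma}$. Therefore
$$\varrho(Y_\Gamma)\leq C|t|^{i_\gamma-h_\gamma},$$
which is the assertion.\qed

\section{Case 2: $\delta=\mu g$}
\label{sec-case2}
Here $\delta>0$, so $Z$ has at least one component $\Gamma$. Fix one and write $Y=Y_\Gamma$.
The right side of \eqref{eq-balance} is zero and no inner sum on the left is positive. Hence
$$\sum_{\gamma\in\Gamma}\nu_\gamma(Y)=0.$$
By Proposition \ref{prop-flux}, we are in one of two sub-cases:
\begin{itemize}
\item Case 2a: $Y$ is a nonzero constant $y_0\in\R^n/\Lambda$.
\item Case 2b: $2\partial Y=v\eta$, with $v\neq0$ null and $\eta\not\equiv0$. The plane $\Pi$
spanned by $\Re v$ and $\Im v$ contains $\Lambda$, and $Y$ takes its values in $\Pi/\Lambda$.
\end{itemize}
Neither $\pi_1$ nor $\pi_2$ is constant on $\Gamma$. Indeed, if $\pi_2$ (say) were constant, then
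$\pi_1$ would be onto and $2\partial Y=\pi_1^*\Phi$, so $X$ would be flat, against (H1).
Thus both projections map $\Gamma$ onto $\oM$.

\subsection{Case 2a}
\begin{proposition}
Case 2a does not occur.
\end{proposition}
\begin{proof}
We have $X\circ\pi_1=X\circ\pi_2+y_0$ outside a finite subset of $\Gamma$. So the closed
surfaces $X(M)$ and $X(M)+y_0$ have a common subset which is dense in each, and they coincide.
The translation by $y_0$ therefore induces a diffeomorphism of $M$. On some open set it is a
local branch of $\pi_1\circ\pi_2^{-1}$, which is holomorphic. As $M$ is connected, the
translation preserves the orientation. This contradicts (H2).
\end{proof}
\begin{remark}
Hypothesis (H2) is needed here. The quotient of a Scherk surface by $k$ times its smallest
period has four ends and genus $k-1$.
\end{remark}

\subsection{Case 2b}
Let $U:M\to\Pi^\perp$ be the orthogonal projection of $X$. It is single valued because
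$\Lambda\subset\Pi$. Let $\Psi=2\partial U$.
\begin{lemma}
\label{lemma-U}
In Case 2b, $B(p,q)=\langle\Psi(p),\Psi(q)\rangle$ for all $p,q\in M$.
\end{lemma}
\begin{proof}
On $\Gamma$, the form $\pi_1^*\Phi$ is orthogonal both to itself and to $\pi_2^*\Phi$. Hence
$$0=\langle\pi_1^*\Phi,\pi_1^*\Phi-\pi_2^*\Phi\rangle=\langle\pi_1^*\Phi,v\rangle\,\eta.$$
Since $\eta\not\equiv0$ and $\pi_1$ is not constant, $\langle\Phi,v\rangle\equiv0$. Now write
$\Phi=v\alpha+\overline v\beta+\Psi$ with scalar forms $\alpha$ and $\beta$. Then
$\langle\Phi,v\rangle=|v|^2\beta$, so $\beta=0$. The lemma follows, because $v$ is null and
orthogonal to $\Pi^\perp$.
\end{proof}
\begin{proposition}
Case 2b does not occur.
\end{proposition}
\begin{proof}
Taking $p=q$ in Lemma \ref{lemma-U}, we see that $\Psi$ is null. So $U$ is an algebraic minimal
map on $\oM$ with values in the euclidean space $\Pi^\perp$. Since $B\not\equiv0$, the lemma also
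shows that $U$ is neither constant nor flat.

Suppose that $\Lambda\neq0$. The poles of $\Psi$ are at most simple, and an algebraic minimal
map to a euclidean space has no simple pole. So $U$ is harmonic on all of $\oM$, hence
constant, a contradiction.

Suppose that $\Lambda=0$. Since $Y$ takes its values in $\Pi$, we have
$U\circ\pi_1=U\circ\pi_2$. As $\Gamma$ is not the diagonal, there are distinct points
$p,q\in M$ with $U(p)=U(q)$. Apply Proposition \ref{prop-flux} to $U-U(p)$. Its order $\nu$ is
at least $1$ at $p$ and at $q$, and at least $0$ at the other points of $M$. At $e_j$ it is at
least $-\theta_j$, because $|U|\leq|X|$. By (H3) the sum of the orders is non-negative. So it
is zero and $U$ is flat, again a contradiction.
\end{proof}

\section{Case 3: $B\equiv0$}
\label{sec-case3}
\begin{proposition}
\label{prop-case3}
If $B\equiv0$, then $\Lambda=0$ and $g=0$. In particular, Case 3 does not occur.
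\end{proposition}
\begin{proof}
Let $V\subset\C^n$ be the complex subspace spanned by the values of $\Phi$. Since $B\equiv0$,
every vector of $V$ is null. By \eqref{eq-null}, the map $\Re:V\to\R^n$ is injective. The
periods of $\Phi$ on $M$ belong to $V$, and their real parts belong to $\Lambda$.

Suppose that $\Lambda\neq0$. By injectivity, all periods are real multiples of one vector
$v\in V$. Let $\ell$ be a complex linear form with $\ell(v)=0$. Then $\ell(\Phi)$ has no periods,
and in particular no residues. Its poles being at most simple, it is an exact holomorphic form
on $\oM$, so it is zero. Thus $\Phi$ is a multiple of $v$, against (H1).

So $\Lambda=0$, and $\Phi$ has no periods. Its primitive is a meromorphic map whose components
have poles bounded by the divisor $E$ of degree $2$. If $g\geq1$, the space of such functions has
dimension at most $2$; otherwise it would contain a function with a single simple pole. This
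space includes the constants, so $\Phi=v\,df$ for one function $f$ and one vector $v\in V$. This
contradicts (H1), so $g=0$.
\end{proof}
All three cases in \eqref{eq-cases} are now excluded, and Theorem \ref{thm-genus} is proved.

\appendix
\section{Auxiliary results}

\subsection{Flux: proof of Proposition \ref{prop-flux}}
\label{app-flux}
We first define $\nu=\nu_\gamma(Y)$ at each point.
\begin{itemize}
\item If $\gamma$ is not a pole of $\partial Y$, then $Y$ extends smoothly to $\gamma$. If
$Y(\gamma)\neq0$, we take $\nu=0$.
\item If $Y(\gamma)=0$, then a lift of $Y$ has the form $\Re(at^\nu)+O(|t|^{\nu+1})$ with
$a\neq0$ null and $\nu\geq1$. Note that $\varrho(y)^2=|y|^2+O(|y|^4)$ near $0$. By
\eqref{eq-null} such a zero is isolated.
\item If $\gamma$ is a pole of weight $\theta$, we take $\nu=-\theta$. For $\Lambda=0$ we use
\eqref{eq-null} and \eqref{eq-end0}. For $\Lambda\neq0$ we use \eqref{eq-end1} and
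$\log\varrho(y)=\frac12|y'|+O(e^{-|y'|})$ as $|y'|\to\infty$.
\end{itemize}
This gives point (1). All these expansions may be differentiated, so
$|t|\,\partial_{|t|}\log\varrho(Y)\to\nu$ uniformly as $t\to0$. Hence the flux of
$\nabla\log\varrho(Y)$ out of a small disk around $\gamma$ tends to $2\pi\nu$. Let $\Gamma'$ be
$\Gamma$ minus the zeros of $Y$ and the poles of $\partial Y$. The divergence theorem gives
\begin{equation}
\label{eq-divergence}
\int_{\Gamma'}\Delta\log\varrho(Y)=-2\pi\sum_{\gamma\in\Gamma}\nu_\gamma(Y),
\end{equation}
the integral being the limit of the integrals outside small disks.

Points (2) and (3) are trivial for constant $Y$, so assume that $Y$ is not constant. If
$\Lambda\neq0$, the product expansion of $\sinh$ gives
$$\varrho(y)=\left|2\sinh\frac{|y'|+iy_n}{2}\right|
=|y|\prod_{k=1}^\infty\frac{|y-2\pi k\xi|\;|y+2\pi k\xi|}{(2\pi k)^2}.$$
The logarithm of the $k$-th factor is $O(k^{-2})$ in $C^2$ on compact subsets of
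$\R^n\setminus\Lambda$, so we may differentiate term by term. Take a small disk in $\Gamma'$ on
which $Y$ is an immersion, and lift $Y$ to $\R^n$ there. Since $Y$ is harmonic and conformal, we
get for either choice of $\Lambda$
\begin{equation}
\label{eq-laplacian}
\Delta\log\varrho(Y)=\sum_{\lambda\in\Lambda}\Delta\log|Y-\lambda|
=|\nabla Y|^2\sum_{\lambda\in\Lambda}\frac{|(Y-\lambda)^\perp|^2}{|Y-\lambda|^4}\geq0,
\end{equation}
where $\perp$ denotes the component normal to the surface. The branch points are isolated, so
the inequality holds on all of $\Gamma'$. With \eqref{eq-divergence}, this proves point (2).

If the sum of the orders is zero, then \eqref{eq-laplacian} vanishes identically. On our disk,
$Y-\lambda$ is then tangent to the surface for every $\lambda\in\Lambda$. Differentiating the
nonzero tangent field $Y$, we find that the second fundamental form satisfies
$\mathrm{II}(Y,\cdot)=0$. Being trace free, it vanishes. So the disk is mapped into an affine
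plane $\Pi$. This plane contains $\Lambda$, since each $Y-\lambda$ is tangent to it. The projection
of $Y$ to $\Pi^\perp$ is harmonic and vanishes on a disk, hence everywhere. Finally, the null
vectors of $\Pi\otimes\C$ form two complex lines, and the meromorphic form $\partial Y$ takes its
values in one of them. This proves point (3).\qed

\subsection{Finite total curvature: proof of Proposition \ref{prop-reduction}}
\label{app-reduction}
We use the monotonicity formula, the compactness theorem for stationary integral varifolds and
Allard's regularity theorem (see \cite{simon}), together with the following two facts.
\begin{itemize}
\item[(F1)] On a complete noncompact surface of finite topology with $K\leq0$, the area $a(R)$ of
a geodesic ball satisfies $\lim 2a(R)/R^2=2\pi\chi-\int K$. See \cite[Chapter 5]{SST}. So the
total curvature is finite if $a(R)=O(R^2)$.
\item[(F2)] Let $\Phi$ be a holomorphic null $\C^n$-valued $1$-form without zeros on a Riemann
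surface, such that the metric $|\Phi|^2$ is complete and has finite total curvature. Then the
surface is a compact Riemann surface minus finitely many points, and $\Phi$ has a pole at each of
them. This is the theorem of Chern and Osserman \cite{CO}; the periods of $\Phi$ play no role in
this part of their proof.
\end{itemize}

By monotonicity, $\area(\Sigma\cap B(x,R))\leq2\pi R^2$ for all $x$ and $R$. If some point had two
preimages, equality would hold there and $\Sigma$ would be a cone. It would then be totally
geodesic, as in Appendix \ref{app-flux}. Being connected and complete, it would be a plane covered
once, which has $\Theta=1$. So $\Sigma$ is embedded, and it is not a plane. We replace $\R^n$ by
the affine span of $\Sigma$, so that $n\geq3$.

\medskip

{\em Step 1: finite genus.} Suppose that $\Sigma$ has $N$ unbounded components outside some ball.
For large $R$, each of them contains a point of norm $2R$, and therefore has area at least
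$\pi R^2$ inside $B(0,3R)$. Hence $N\leq18$, and $\Sigma$ has finite topology. By (F1) and (F2),
the inclusion of $\Sigma$ is an algebraic minimal map with $\Lambda=0$. Hypotheses (H1) and (H3)
are clear. So is (H2), since a nonflat surface invariant under a translation has infinite total
curvature.

\medskip

{\em Step 2: a screw motion.} Now suppose that the group $G$ of isometries of $\R^n$ preserving
$\Sigma$ is infinite. It is closed, and it acts faithfully on $\Sigma$. If $G$ is not discrete, the
Riemann surface $\Sigma$ has a one-parameter group of automorphisms. Its fundamental group is then
abelian \cite[Section V.4]{FK}. As $\Sigma$ is not compact, it has genus zero and Step 1 applies.

If $G$ is discrete, then by Bieberbach's theorem it has a finitely generated abelian subgroup of
finite index. So it contains an element $T$ of infinite order, which can have no fixed point. In
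suitable coordinates,
$$T(x)=Ax+l\xi\qquad\text{with }A\in O(n),\quad A\xi=\xi,\quad l>0.$$

\medskip

{\em Step 3: tangent cones.} Let $\mathcal C$ be a varifold limit of $\frac{1}{R_k}\Sigma$ with
$R_k\to\infty$. It is a stationary integral cone of density $2$. The rescaled motions $T$ converge
to $A$, so $\mathcal C$ is invariant under the closed group generated by $A$. Given $h\in\R$, choose
integers $j_k$ with $j_kl/R_k\to h$. A subsequence of the rescaled motions $T^{j_k}$ converges to
$x\mapsto A'x+h\xi$, with $A'$ in that group. So $\mathcal C$ is invariant under all translations
along $\xi$. It is therefore a sum of four half-planes $\R^+v_j+\R\xi$, where the unit vectors
$v_j\perp\xi$ satisfy $v_1+v_2+v_3+v_4=0$.

We claim that the span $W$ of $\xi,v_1,\cdots,v_4$ is $\R^n$. Let $U$ be the orthogonal projection
on $W^\perp$, and let $f=(1+|U|^2)^{1/2}$. The function $f$ is invariant under $T$, and on $\Sigma$
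it satisfies $\Delta f\geq|\nabla U|^2/f^3$. Fix a smooth function $\chi\geq0$ equal to $1$ on
$[0,1]$ and to $0$ on $[2,\infty)$, and let $\psi_k=\chi(|x'|/R_k)$. On the quotient $\Sigma/T$,
the function $\psi_k$ has compact support, and:
\begin{itemize}
\item $|\Delta\psi_k|\leq CR_k^{-2}$, because $\Sigma$ is minimal.
\item The support of $\psi_k$ has area at most $CR_k$, because $\lfloor R_k/l\rfloor$ disjoint copies
of it fit in $B(0,3R_k)$.
\item $f=o(R_k)$ on this support, because $\frac{1}{R_k}\Sigma$ converges to the support of
$\mathcal C$ locally in Hausdorff distance.
\end{itemize}
Consequently
$$\int_{\Sigma/T}\psi_k\frac{|\nabla U|^2}{f^3}\leq\int_{\Sigma/T}f\,\Delta\psi_k\to0.$$
So $U$ is constant on $\Sigma$. As $\Sigma$ spans $\R^n$, the claim follows.

If two of the $v_j$ were equal, the other two would both be opposite to them, and $W$ would be a
plane. So the four half-planes are distinct. The matrix $A$ permutes the $v_j$, which span
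$\xi^\perp$, so a power of $T$ is a translation.

\medskip

{\em Step 4: the quotient.} Consider the closed group of translations that preserve $\Sigma$ and
its orientation. It is nontrivial by Step 3. If it contains $y$, then $\mathcal C$ is invariant
under $\R y$, so $y$ is parallel to $\xi$. It is not all of $\R\xi$, since $\Sigma$ would then be a
cylinder over a straight line. After scaling, this group is $\Lambda=2\pi\Z\xi$. The inclusion $X$
of $M=\Sigma/\Lambda$ in $\R^n/\Lambda$ satisfies (H1) and (H2).

By Step 3, every cone $\mathcal C$ is smooth and has multiplicity one away from the axis $\R\xi$.
By Allard's theorem the convergence is smooth there. Hence the proper function $|x'|$ on $M$ has no
critical point outside a compact set, and $M$ has finite topology. We have also seen that $M$ has
linear area growth. By (F1) and (F2), $\Phi=2\partial X$ is meromorphic with a pole at each end.
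These poles are simple, since a pole of higher order produces quadratic area growth. Finally
$\sum\theta_j=\Theta(\Sigma)=2$.\qed

\subsection{Genus zero: proof of Proposition \ref{prop-genus0}}
\label{app-genus0}
For $\Lambda=0$ the result is in \cite{HO}, but the computation is short.

If $\Lambda=0$ and $r=1$, put the end at $\infty$. Up to a translation, $X=\Re(az^2+bz)$, and the
nullity of $\Phi$ means that $\langle a,a\rangle=\langle a,b\rangle=\langle b,b\rangle=0$. By (H1),
$a$ and $b$ are independent. After translating $z$, they are also orthogonal for the hermitian
product. By \eqref{eq-null}, $X(M)$ is similar to the complex parabola.

If $\Lambda=0$ and $r=2$, put the ends at $0$ and $\infty$. Then $\Phi=(-az^{-2}+cz^{-1}+b)\,dz$
with $c$ real, so $X$ is given by \eqref{eq-HO}. The nullity of $\Phi$ gives the stated relations
between $a$, $b$ and $c$. If $a$ and $b$ were dependent, we would get $c=0$ and $X$ would be flat.

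\medskip

Let $\Lambda\neq0$. By Proposition \ref{prop-case3}, whose proof did not assume $g\geq1$, we have
$B\not\equiv0$. Then \eqref{eq-intersection} gives $r-2=d\geq\mu\geq2$. So there are four ends, each
of weight $\frac12$. Their residues $-(v_j+i\epsilon_j\xi)$ add up to zero. Thus $\sum v_j=0$, and we
may label the ends so that $\epsilon_1=\epsilon_2=1$ and $\epsilon_3=\epsilon_4=-1$. Let
$w_k=\frac12(v_1+v_{k+1})$ for $k=1,2,3$. Then
\begin{align*}
v_1&=w_1+w_2+w_3,& v_2&=w_1-w_2-w_3,\\
v_3&=-w_1+w_2-w_3,& v_4&=-w_1-w_2+w_3.
\end{align*}
Since these are unit vectors, the $w_k$ are pairwise orthogonal and $\sum|w_k|^2=1$.

By a M\"obius transformation, place $e_1,\cdots,e_4$ at $\zeta,-\zeta,\zeta^{-1},-\zeta^{-1}$, where
$\zeta=e^{i\varphi}$ for some complex number $\varphi$ with $\sin2\varphi\neq0$. Collecting the
coefficients of the $w_k$, we obtain
$$-\Phi=(w_1+i\xi)\,\omega_1+w_2\,\omega_2+w_3\,\omega_3,$$
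where, with $Q=z^4-2z^2\cos2\varphi+1$,
$$\omega_1=4i\sin2\varphi\,\frac{z\,dz}{Q},\qquad
\omega_2=4\cos\varphi\,\frac{(z^2-1)\,dz}{Q},\qquad
\omega_3=4i\sin\varphi\,\frac{(z^2+1)\,dz}{Q}.$$
These forms satisfy $\omega_1^2=\sin^2\varphi\;\omega_2^2+\cos^2\varphi\;\omega_3^2$. Write
$|w_1|=\sin\tau$ with $0\leq\tau\leq\pi/2$. By (H1), $\tau\neq\pi/2$. The nullity of $\Phi$ reads
$$\cos^2\tau\;\omega_1^2=|w_2|^2\omega_2^2+|w_3|^2\omega_3^2.$$
As $\omega_2^2$ and $\omega_3^2$ are linearly independent, we get $|w_2|^2=\cos^2\tau\sin^2\varphi$ and
$|w_3|^2=\cos^2\tau\cos^2\varphi$. In particular $\varphi$ is real. In suitable orthonormal
coordinates,
$$\Phi=(\cos\tau\sin\varphi\;\omega_2,\;\cos\tau\cos\varphi\;\omega_3,\;\sin\tau\;\omega_1,\;i\omega_1).$$
Now
$$(\sin\varphi\;\omega_2,\;\cos\varphi\;\omega_3,\;i\omega_1)
=-2\sin2\varphi\,\big(1-z^2,\,-i(1+z^2),\,2z\big)\frac{dz}{Q}$$
is the Weierstrass representation of a singly periodic Scherk surface, and $\Re\int\omega_1$ is, up
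to sign, the harmonic conjugate of its height. So $X$ has the form \eqref{eq-tower}.\qed

\subsection{Proofs of the corollaries}
\label{app-corollaries}
\begin{proof}[Proof of Corollary \ref{cor-planes}]
We have $\Theta(\Sigma)=2$. By Allard's theorem, $\frac1R\Sigma$ converges smoothly away from the
origin, so $\Sigma$ has finite topology and two ends. By Theorem \ref{thm-main} it is given by
\eqref{eq-HO}, up to a translation. The planes $\Pi_1$ and $\Pi_2$ are spanned by the real and
imaginary parts of $a$ and of $b$. The vector $c$ is orthogonal to both planes, so $c=0$ and
$\langle a,b\rangle=0$. By \eqref{eq-null}, the map $\Re:\C a+\C b\to\R^4$ is a similarity. It carries
multiplication by $i$ to the required complex structure.
\end{proof}
\begin{proof}[Proof of Corollary \ref{cor-curvature}]
We may assume that the total curvature is finite. Then $\int|K|$ is $2\pi$ times the degree of the
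Gauss map $[\Phi]$, see \cite{CO}. If there are $r$ ends, this degree is $2g-2+r+\Theta$. The integer
$\Theta$ is not $1$, since the surface is not a plane, and it is not $2$, by Theorem \ref{thm-main}.
So $r+\Theta\geq4$.
\end{proof}
\begin{proof}[Proof of Corollary \ref{cor-willmore}]
Suppose that a point has $k\geq2$ preimages. An inversion centered at this point produces a properly
immersed surface with the same genus and with density $k$ at infinity. It lowers $\int|H|^2$ by
exactly $4\pi k$, see \cite[Section 2]{BK}. So $k=2$ and the inverted surface is minimal. Its genus
is finite and positive, which contradicts Theorem \ref{thm-main}.
\end{proof}

\subsection{A non-orientable example}
\label{app-nonorientable}
Let $f_k(z)=z^k/(z^4-1)$ and
$$X=\left(f_1+\overline{f_3},\;\sqrt3\,\Im f_2,\;\Im f_0\right)\in\C\times\R^2.$$
\begin{proposition}
The map $X$ induces a complete minimal immersion in $\R^4$ of the projective plane minus two points,
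with finite total curvature and two embedded planar ends.
\end{proposition}
\begin{proof}
The map is harmonic on the Riemann sphere minus the fourth roots of unity. It is conformal if and
only if $4f_1'f_3'=3(f_2')^2+(f_0')^2$. Multiplied by $(z^4-1)^4$, this is the identity
$$4z^2(3z^4+1)(z^4+3)=12z^2(z^4+1)^2+16z^6.$$
The antipodal map $\sigma(z)=-1/\overline z$ satisfies $f_k\circ\sigma=(-1)^{k+1}\overline{f_{4-k}}$.
Since $f_4=1+f_0$, we get $X\circ\sigma=X$. There is no branch point in $\C$, because $f_0'$ vanishes
only at $0$ and $f_1'(0)\neq0$. By symmetry there is none at $\infty$. At the four punctures
$\partial X$ has double poles without residue, so the ends are embedded and planar. They are
identified in pairs by $\sigma$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BK} M. Bauer, E. Kuwert: Existence of minimizing Willmore surfaces of prescribed genus.
Int. Math. Res. Not. 2003, no. 10, 553--576 (2003).
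\bibitem{BR} E. F. Beckenbach, T. Rad\'o: Subharmonic functions and minimal surfaces.
Trans. Amer. Math. Soc. 35, 648--661 (1933).
\bibitem{bi} Y. Bi: Minimal surfaces with density two at infinity. arXiv:2611.08212 (2026).
\bibitem{CO} S.-S. Chern, R. Osserman: Complete minimal surfaces in euclidean $n$-space.
J. Analyse Math. 19, 15--34 (1967).
\bibitem{EFM} N. Edelen, L. A. Franco Reyna, P. Minter: Entire area-minimizing surfaces in $\R^n$ of
density two are quadratic or planar. arXiv:2606.15795 (2026).
\bibitem{EWW} T. Ekholm, B. White, D. Wienholtz: Embeddedness of minimal surfaces with total boundary
curvature at most $4\pi$. Ann. of Math. 155, 209--234 (2002).
\bibitem{FK} H. M. Farkas, I. Kra: Riemann Surfaces, Second Edition. Graduate Texts in Mathematics 71.
Springer Verlag (1992).
\bibitem{HO} D. Hoffman, R. Osserman: The geometry of the generalized Gauss map.
Mem. Amer. Math. Soc. 28, no. 236 (1980).
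\bibitem{HTW} D. Hoffman, M. Traizet, B. White: Helicoidal minimal surfaces of prescribed genus, II.
arXiv:1304.6180 (2013).
\bibitem{LS} T. Lamm, R. M. Sch\"atzle: Conformal Willmore tori in $\R^4$.
J. Reine Angew. Math. 742, 281--301 (2018).
\bibitem{lee} J. Lee: Minimal surfaces in $\R^4$ like the Lagrangian catenoid. arXiv:2101.06836 (2021).
\bibitem{LY} P. Li, S.-T. Yau: A new conformal invariant and its applications to the Willmore conjecture
and the first eigenvalue of compact surfaces. Invent. Math. 69, 269--291 (1982).
\bibitem{MW} W. H. Meeks III, M. Wolf: Minimal surfaces with the area growth of two planes: the case of
infinite symmetry. J. Amer. Math. Soc. 20, 441--465 (2007).
\bibitem{RT} H. Rosenberg, E. Toubiana: Complete minimal surfaces and minimal herissons.
J. Differential Geom. 28, 115--132 (1988).
\bibitem{schoen} R. Schoen: Uniqueness, symmetry, and embeddedness of minimal surfaces.
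J. Differential Geom. 18, 791--809 (1983).
\bibitem{SST} K. Shiohama, T. Shioya, M. Tanaka: The Geometry of Total Curvature on Complete Open
Surfaces. Cambridge Tracts in Mathematics 159. Cambridge University Press (2003).
\bibitem{simon} L. Simon: Lectures on Geometric Measure Theory. Proc. Centre Math. Anal. 3.
Australian National University (1983).
\bibitem{traizet} M. Traizet: A balancing condition for weak limits of minimal surfaces.
Comment. Math. Helv. 79, 798--825 (2004).
\bibitem{WW} M. Weber, M. Wolf: Minimal surfaces of least total curvature and moduli spaces of plane
polygonal arcs. Geom. Funct. Anal. 8, 1129--1170 (1998).
\end{thebibliography}
\end{document}
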